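\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\co}{\colon\thinspace}

\begin{document}

\title{\textbf{Hyperbolization from the boundary}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an oriented atoroidal Poincar\'e duality pair of dimension three whose boundary has negative Euler characteristic is homotopy equivalent to a compact hyperbolizable $3$--manifold.
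This answers Wall's realization question for such pairs and implies the Kapovich--Kleiner conjecture for torsion--free groups.
The hyperbolic structure, and with it the skinning map, is obtained from a single orthogonal projection.
\end{abstract}

\bigskip

\noindent
Let $M$ be a compact oriented irreducible atoroidal $3$--manifold whose boundary $S$ is nonempty, is incompressible, and has no spheres or tori.
By Thurston's Hyperbolization Theorem and the deformation theory of Ahlfors, Bers, Marden, and Sullivan, each conformal structure $X$ on $S$ is the conformal boundary of a unique convex cocompact structure $M^X$, see \cite{Kapovich}.
The covers of $M^X$ associated to the components of $S$ are quasifuchsian, and their new conformal boundaries make up the \textit{skinning surface} $\sigma_M(X)$.

Thurston's construction is an induction along a hierarchy, each step of which solves a fixed point problem for a skinning map.
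It says little about how the topology determines the geometry, and the estimates on $\sigma_M$ in \cite{Kent,KM,BKM,LZ} are steps toward an answer.
Kent and Minsky \cite{KM} begin from the fact that an end of $M^X$ is described explicitly by the developing map of its conformal boundary.
We show that this developing map can itself be written down from the fundamental group and $X$.
The construction does not need to know that $M$ is hyperbolic, or even that it is a manifold.

By a \textit{Poincar\'e pair} we mean a CW pair $(M,S)$ of the following kind.
The space $M$ is connected and aspherical, with fundamental group $G$.
The subspace $S$ is a nonempty closed oriented surface, possibly disconnected, with no spherical components.
There is a class $[M]$ in $H_3(M,S;\ZZ)$ with $\partial[M]=[S]$ such that
\[
 \frown [M] \co H^k(M;V)\longrightarrow H_{3-k}(M,S;V)
\]
is an isomorphism for every $k$ and every $\ZZ G$--module $V$.\footnote{When $S$ is $\pi_1$--injective, these are the oriented $\mathrm{PD}_3$--pairs of Bieri and Eckmann \cite{BE}, as $\mathrm{PD}_2$--groups are surface groups \cite{EM,EL}. We do not assume that $S$ is $\pi_1$--injective or that $G$ is finitely presented.}
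The pair is \textit{atoroidal} if every $\ZZ^2$ in $G$ is conjugate into the image of the fundamental group of a torus in $S$.

\begin{theorem}\label{Main}
Let $(M,S)$ be an atoroidal Poincar\'e pair with $\chi(S)<0$.
There is a compact $3$--manifold $N_0$ whose interior has a geometrically finite hyperbolic metric, and a homotopy equivalence $N_0\to M$ that restricts to a homeomorphism $\partial N_0\to S$.
The conformal boundary may be prescribed on the components of $S$ that are not tori.
\end{theorem}

Wall asked whether Poincar\'e duality characterizes the groups of aspherical $3$--manifolds.
The classical affirmative answers assume a great deal about the group, such as solvability or the presence of a suitable normal subgroup, see \cite{Wall,Hillman,Bowditch}.
For word hyperbolic groups the closest results are those of Markovic \cite{Markovic} and Ha\"issinsky \cite{Haissinsky}, who assume either a cubulation or a boundary of conformal dimension less than two.
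Theorem \ref{Main} assumes no negative curvature, no splitting, and no residual property.

If $M$ is a compact irreducible $3$--manifold, then the homotopy equivalence is homotopic to a homeomorphism by Waldhausen's theorem \cite[Theorem 13.6]{Hempel}.
So we recover Thurston's theorem for manifolds with a boundary component of genus at least two.
Our proof uses neither his theorem nor Perelman's.

\begin{corollary}\label{Carpet}
A torsion--free word hyperbolic group whose boundary is a Sierpi\'nski carpet is the fundamental group of a compact hyperbolic $3$--manifold with totally geodesic boundary.
\end{corollary}

\begin{corollary}\label{Closed}
An orientable $\mathrm{PD}_3$--group that contains no $\ZZ^2$ and splits nontrivially over a closed orientable surface group of genus at least two is the fundamental group of a closed hyperbolic $3$--manifold.
\end{corollary}

Corollary \ref{Carpet} is the torsion--free case of a conjecture of Kapovich and Kleiner \cite{KK}.
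They showed that their conjecture follows from Cannon's, and so any proof of the latter gives another proof of this corollary.

Here is the plan of the argument.

Let $\Omega$ be the preimage of $S$ in the universal cover of $M$.
It is a Riemann surface, usually with infinitely many components, and we wish to fit these components together into a Riemann sphere.
Functions on $G$ with square summable gradient give rise to a closed space $L$ of square integrable $1$--forms on $\Omega$.
Poincar\'e duality implies that $L^\perp=*L$, just as for the exact forms on a sphere (Section \ref{Duality.section}).
This lets us solve the $\bar\partial$--equation and find a meromorphic function on $\Omega$ with a single pole.
Since functions of finite energy may be composed with Lipschitz maps, Stokes' theorem shows that this function takes almost every value exactly once.
So $\Omega$ falls into a $G$--invariant family of Riemann spheres, and the stabilizer $\Gamma$ of each is Kleinian (Section \ref{Spheres.section}).

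At this point $\Gamma$ might be degenerate or infinitely generated.
To rule this out we show that, on average, the spheres are attached to one another in the pattern of a tree (Sections \ref{Fomin.section} and \ref{Measures.section}).
Bounded cochains then extend from $\Gamma$ to $G$.
Since $S$ bounds a finite chain in $M$, the manifold $\HH^3/\Gamma$ has finite volume away from its conformal boundary (Section \ref{Proof.section}).

Several ingredients are old.
Section \ref{Duality.section} rests on the weak exactness of $L^2$--cohomology found by Cheeger and Gromov \cite{CG}.
Section \ref{Spheres.section} is modeled on the uniformization of a planar surface by Dirichlet's principle, due to Hilbert, Koebe, and Courant \cite{Courant}; for a connected planar surface, Maskit \cite{Maskit} realized the conformal automorphisms by M\"obius transformations.
Summing over cosets to extend a cocycle is familiar from the work of Hull and Osin \cite{HO}, and the last step is the straightening argument of Gromov and Thurston.

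\medskip
\noindent\textbf{Pairs with tori.}
Without the atoroidal hypothesis, the construction finds the hyperbolic piece next to a given component of the boundary.

If $\Gamma$ is a torsion--free Kleinian group with domain of discontinuity $\Omega_\Gamma$, we let $\overline N_\Gamma=(\HH^3\cup\Omega_\Gamma)/\Gamma$.

\begin{theorem}\label{General}
Let $(M,S)$ be a Poincar\'e pair, let $X$ be a conformal structure on $S$, and let $S_0$ be a component of $S$.
There is a torsion--free Kleinian group $\Gamma$ and a $\pi_1$--injective map $\overline N_\Gamma\to M$ that carries $\partial\overline N_\Gamma$ biholomorphically onto a union $S'\supset S_0$ of components of $S$.
The manifold $\overline N_\Gamma$ is the union of a compact manifold and finitely many rank two cusps.
\end{theorem}

When $S_0$ is a torus, the group $\Gamma$ is elementary.
So the method says nothing about pairs bounded only by tori, nor about closed $\mathrm{PD}_3$--groups with no given splitting.
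We do not settle Wall's question in those cases.

\medskip
\noindent\textbf{The skinning map.}
Return to the manifold $M$ of the first paragraph.
The space $L$ depends only on $M$, and $X$ determines the orthogonal projection $\Pi$ onto it.
Let $z$ be a coordinate centered at a point of a component $U$ of $\Omega$, and let $\chi$ be a cutoff function equal to $1$ near that point.
The proof of Theorem \ref{Main} shows that $\Omega$ is a single sphere, and that a developing map $\varphi$ for the conformal boundary of $M^X$ is given by
\[
 d\varphi=d(\chi/z)-2\,\Pi\big(\bar\partial\chi/z\big).
\]
The corresponding component of $\sigma_M(X)$ is the quotient of $\Chat-\overline{\varphi(U)}$ by the stabilizer of $U$.

\medskip
\noindent\textbf{Notation.}
Functions and forms are real unless we say otherwise, and a space and its complexification have the same name.
We write $\one_Y$ for the indicator function of $Y$ and $W^{k,2}$ for Sobolev spaces.
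The Laplacian $\Delta$ is nonpositive.
We often use the facts that the $L^2$--norm of a $1$--form on a surface is conformally invariant, that $W^{2,2}$--convergence on a surface is locally uniform, and that the smooth functions vanishing near a given finite set are dense in $W^{1,2}(\Chat)$.

\section{Fomin's identity}\label{Fomin.section}

A \textit{network} is a finite set $A$ with a conductance $c(e)\geq0$ on each unordered pair $e=\{a,a'\}$, or \textit{edge}.
Its energy is $Q(t)=\sum_e c(e)(t_a-t_{a'})^2$, and it is \textit{connected} if $Q$ vanishes only on constants.

Let $A$ be a connected network and let $B\subset A$ be nonempty.
The \textit{harmonic measure} $h(a,b)$ is the value at $a$ of the function of least energy that agrees with $\one_{\{b\}}$ on $B$.
A \textit{forest rooted at $B$} is a set of edges that becomes a spanning tree when $B$ is collapsed to a point.
It joins each $a$ to a unique \textit{root} $r(a)$ in $B$.
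We choose such a forest at random, with probability proportional to its \textit{weight}, the product of its conductances.
The following is a form of the all minors matrix tree theorem.

\begin{theorem}[Chaiken \cite{Chaiken}, Fomin \cite{Fomin}]\label{Fomin.theorem}
If $a_0,\dots,a_k$ lie in $A$ and $\beta$ is an alternating function on $B^{k+1}$, then
\[
 \mathbb{E}\,\beta\big(r(a_0),\dots,r(a_k)\big)=\sum_{b_0,\dots,b_k\in B}\beta(b_0,\dots,b_k)\prod_l h(a_l,b_l).
\]
\end{theorem}

\begin{proof}
Both sides vanish if two of the $a_l$ agree, and an $a_l$ in $B$ merely fixes a variable.
So assume that the $a_l$ are distinct points of $A-B$.
It suffices to show that each minor $\det\big(h(a_l,b_m)\big)$ is the expectation of $\det\big(\one_{\{b_m\}}(r(a_l))\big)$.

Let $(P\ \ P_B)$ be the signed incidence matrix, with rows indexed by edges and columns by $A-B$ and $B$.
Let $C$ be the diagonal matrix of conductances, so that $h=-(P^TCP)^{-1}P^TCP_B$ on $A-B$.
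Form $P'$ by replacing the column $a_l$ of $P$ with the column $b_l$ of $-P_B$, for each $l$.
By Cramer's rule and the Cauchy--Binet formula, the minor is
\[
 \frac{\det P^TCP'}{\det P^TCP}=\frac{\sum_\Phi c(\Phi)\det P_\Phi\det P'_\Phi}{\sum_\Phi c(\Phi)(\det P_\Phi)^2},
\]
where $\Phi$ ranges over sets of $|A-B|$ edges and $c(\Phi)$ is the weight.
Now $\det P_\Phi$ is $\pm1$ if $\Phi$ is a rooted forest, and is zero otherwise.
In the first case $\det P'_\Phi/\det P_\Phi$ is the same minor for the network $\Phi$, in which the harmonic measure of $a$ is concentrated at $r(a)$.
\end{proof}

We apply this to networks that fall apart into clusters.

\begin{lemma}\label{Cluster}
Let $A=\bigsqcup_{j\in J}A_j$.
Let $c_n$ be connected networks on $A$ converging to a network $c$ whose components are the $A_j$, and let $h^i_n$ be the harmonic measure of $c_n$ on $A_i$.
Let $k\geq2$, let $a_0,\dots,a_k$ lie in $A$, and let $\beta_i$ be alternating on $A_i^{k+1}$ with $|\beta_i|\leq1$.
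Then
\[
 \limsup_{n\to\infty}\ \sum_{i\in J}\ \Big|\sum_{b_0,\dots,b_k\in A_i}\beta_i(b_0,\dots,b_k)\prod_l h^i_n(a_l,b_l)\Big|\leq1 .
\]
\end{lemma}

\begin{proof}
Call a forest rooted at $A_i$ \textit{good} if its restriction to $A_j$ is connected for each $j\neq i$.
If this fails for some $j$, then two components of the restriction are joined by an edge $e$ with $c(e)>0$.
With $A_i$ collapsed, adding $e$ creates a cycle, and this cycle contains an edge $e'$ that leaves $A_j$.
Exchanging $e'$ for $e$ multiplies the weight by $c_n(e)/c_n(e')$, which tends to infinity.
There are finitely many forests, and so the random one is good with probability tending to one.

A good forest consists of a spanning tree of each $A_j$ with $j\neq i$, together with a set $\tau$ of edges between clusters that forms a tree on $J$.
Conditioned on the forest being good, the probability of $\tau$ is proportional to its weight.
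This law does not depend on $i$.

The root $r_i(a)$ is determined by $\tau$.
It is $a$ if $a$ lies in $A_i$, and is otherwise the point at which the path in $\tau$ from the cluster of $a$ enters $A_i$.
If $\beta_i(r_i(a_0),\dots,r_i(a_k))\neq0$, then the first three roots are distinct.
So no two of the clusters of $a_0$, $a_1$, $a_2$ lie in one component of $\tau-i$, and $i$ is their median in $\tau$.
For each $\tau$ this happens for at most one $i$, and the lemma follows from Theorem \ref{Fomin.theorem}.
\end{proof}

\section{Dirichlet functions and duality}\label{Duality.section}

Fix a Poincar\'e pair $(M,S)$, a conformal structure $X$ on $S$, a conformal metric, and a smooth triangulation.
Let $\Omega$ be the preimage of $S$ in the universal cover $\widetilde M$.
The group $G$ acts on $\Omega$ freely, properly, cocompactly, and holomorphically.

By duality, the cohomology of $G$ vanishes above degree three and commutes with direct limits.
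So $G$ is torsion--free and of type $\mathrm{FP}_\infty$ \cite[VIII.4.8]{Brown}.
In particular it is finitely generated, and we may replace $M$, relative to $S$, by a complex whose $1$--skeleton is finite and whose vertices are those of $S$.
The module of cellular $1$--cycles of $\widetilde M$ is then finitely generated over $\ZZ G$.

Let $F\subset\Omega$ be a union of triangles, one from each orbit, and let $\Sigma$ be a finite symmetric generating set of $G$ containing the identity.
For $f$ in $W^{1,2}_{\mathrm{loc}}(\Omega)$, let
\[
 E(f)=\int_\Omega|df|^2
 \qquad\text{and}\qquad
 D(f)=\sum_{g\in G}\ \sum_{s\in\Sigma}\ \int_{gF}\int_{gsF}|f(x)-f(y)|^2\,dy\,dx .
\]
Let $\Dir$ be the space of $f$ for which both are finite, and let
\[
 L=\text{the closure of }\{df \mid f\in\Dir\}\text{ among the $L^2$ $1$--forms on }\Omega .
\]
All of these objects are $G$--invariant.
Note that $D$ restricts which functions are allowed, but plays no part in the closure.

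The space $\Dir$ contains $W^{1,2}(\Omega)$ and the constants.
Lipschitz functions of finitely many elements of $\Dir$ lie in $\Dir$, and composing with a $1$--Lipschitz function on $\RR$ increases neither $E$ nor $D$.
Since $\Sigma$ generates, each compact $K\subset\Omega$ has a constant $C_K$ with
\begin{equation}\label{Poincare}
 \inf_{c\in\RR}\int_K|f-c|^2\leq C_K\,D(f).
\end{equation}
So $\Dir/\RR$ is a Hilbert space for each of the forms $E+D/n$.

We shall apply duality with $V=\ell^2(G)$, over $\CC$.
Let $\mathcal N$ be the von Neumann algebra of operators on $V$ that commute with $G$.
See \cite[Chapter 1]{Luck} for its trace and dimension function.

\begin{lemma}\label{Trace}
Let $T\co V^m\to V^k$ be given by a matrix over $\ZZ G$, and let $\zeta$ lie in the closure of the image of $T$.
There are projections $p_n$ in $\mathcal N$ converging strongly to the identity such that $p_n\zeta$ lies in the image of $T$.
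\end{lemma}

\begin{proof}
Let $e_n$ be the spectral projection of $TT^*$ for the interval $(0,1/n)$.
These commute with $\mathcal N$ and decrease to zero, and so the dimensions of their ranges tend to zero.
Let $p_n$ be the largest projection in $\mathcal N$ that kills $e_n\zeta$.
The Hilbert module generated by $e_n\zeta$ has dimension $\operatorname{tr}(1-p_n)$ and lies in the range of $e_n$.
So $\operatorname{tr}p_n\to1$, and $p_n\to1$ strongly.
The vector $p_n\zeta$ is killed by $e_n$ and is orthogonal to $\ker TT^*$.
It therefore lies in the spectral subspace for $[1/n,\infty)$, which is contained in the image of $T$.
\end{proof}

\begin{theorem}\label{Lagrangian}
An $L^2$ form $\alpha$ on $\Omega$ lies in $L$ if and only if $\int_\Omega\alpha\wedge\alpha'=0$ for all $\alpha'$ in $L$.
In other words, $L^\perp=*L$.
\end{theorem}

\begin{proof}
We work over $\CC$, and begin by passing to cochains as in \cite{Dodziuk}.

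Cochains on $S$ with coefficients in $V$ are the same as square summable cochains on $\Omega$.
If $a$ is such a $1$--cocycle, let $a^\sharp$ be its Whitney form, which on each triangle is the differential of an affine function with increments $a$.
The map $a\mapsto a^\sharp$ is bounded, and
\begin{equation}\label{Cup}
 \int_\Omega a^\sharp\wedge b^\sharp=\langle a\smile b,[S]\rangle,
\end{equation}
where coefficients are multiplied using the standard bilinear form on $V$.

Every closed $L^2$ form $\alpha$ equals $a^\sharp+du$ for some such $a$ and some $u$ in $W^{1,2}(\Omega)$.
Indeed, let $u_v$ be the primitive of $\alpha$ with mean zero on the star of the vertex $v$, and let $\lambda_v$ be the barycentric coordinate.
By the Poincar\'e inequality we may take $a(v,w)=u_v-u_w$ and $u=\sum\lambda_vu_v$.
Since $\Omega$ is complete, the forms $du$ with $u$ in $W^{1,2}(\Omega)$ pair trivially with closed $L^2$ forms.

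As $\widetilde M$ is simply connected, the elements of $Z^1(M;V)$ are the square summable coboundaries of functions on its vertices.
The piecewise affine extension of such a function lies in $\Dir$.
Conversely, let $f$ be in $\Dir$.
Choose a vertex $v$ in each orbit, and assign to $gv$ the mean of $f$ over $gF$.
Since $D(f)$ is finite, this function has square summable coboundary, and its extension differs from $f$ by an element of $W^{1,2}(\Omega)$.
So
\[
 d\Dir=\big\{(b|_S)^\sharp \mid b\in Z^1(M;V)\big\}+dW^{1,2}(\Omega).
\]

The class $[S]$ vanishes in $H_2(M)$, and so \eqref{Cup} shows that $L$ pairs trivially with itself.

Now suppose that $\alpha$ pairs trivially with $L$.
Then $\alpha$ is closed, and we may assume that $\alpha=a^\sharp$.
By \eqref{Cup}, the cycle $\zeta=a\frown[S]$ in $C_1(M;V)=V^k$ is annihilated by $Z^1(M;V)$.
It therefore lies in the closure of the boundaries.
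The boundaries form the image of a finite matrix over $\ZZ G$, and so Lemma \ref{Trace} provides $p_n\to1$ such that $(p_na)\frown[S]$ vanishes in $H_1(M;V)$.
Duality identifies the maps
\[
 H^1(M;V)\to H^1(S;V)\qquad\text{and}\qquad H_2(M,S;V)\to H_1(S;V)
\]
up to sign.
So the class of $p_na$ is restricted from $M$, and $(p_na)^\sharp$ lies in $d\Dir$.
Letting $n$ tend to infinity, we find that $\alpha$ lies in $L$.
\end{proof}

\section{Assembling the spheres}\label{Spheres.section}

A \textit{chart} is a conformal embedding $\varphi$ of a union $\Omega'$ of components of $\Omega$ onto a set of full measure in $\Chat$, such that $\varphi^*du$, extended by zero, lies in $L$ for every $u$ in $W^{1,2}(\Chat)$.
We show that charts exist and are unique.

\begin{lemma}\label{Constancy}
If $m$ is locally integrable on $\CC$ and $\int m\,d\psi\wedge d\psi'=0$ for all $\psi$ and $\psi'$ in $C_c^\infty(\CC)$, then $m$ is constant almost everywhere.
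\end{lemma}

\begin{proof}
Take $\psi'$ equal to either real coordinate on the support of $\psi$.
This shows that both distributional derivatives of $m$ vanish.
\end{proof}

\begin{proposition}\label{Existence}
For each $p$ in $\Omega$ there is a holomorphic map $\varphi\co\Omega\to\Chat$ with the following properties.
\begin{enumerate}
\item The restriction of $\varphi$ to the union $\Omega'$ of the components on which it is nonconstant is a chart, and $p$ lies in $\Omega'$.
\item If $\psi$ is smooth on $\Chat$ and constant near $\infty$, then there are uniformly bounded $g_n$ in $\Dir$ with $g_n\to\psi\circ\varphi$ almost everywhere and $dg_n\to d(\psi\circ\varphi)$ in $L^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $z$ be a coordinate centered at $p$, and let $\chi$ be smooth, compactly supported in its domain, and equal to $1$ on a disk $B$ about $p$.
Let $\theta=\bar\partial\chi/z$, a smooth $(0,1)$--form, and let $\Pi$ be the orthogonal projection onto $L$.
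Theorem \ref{Lagrangian} gives $1-\Pi=-*\Pi\,*$.
Since $*\theta=i\theta$, we have
\[
 \theta=\Pi\theta-i*\Pi\theta=2(\Pi\theta)^{0,1}.
\]
So $\alpha=-2\Pi\theta$ lies in $L$, and $d(\chi/z)+\alpha$ has type $(1,0)$ away from $p$.

Choose complex valued $f_n$ in $\Dir$ with $df_n\to\alpha$ and with mean zero on $B$.
On each component of $\Omega$, the $f_n$ converge in $W^{1,2}_{\mathrm{loc}}$ once suitable constants are subtracted.
Pass to a subsequence so that, on each component, these constants converge in $\Chat$ and the convergence of the functions holds almost everywhere.
Then $\varphi_n=\chi/z+f_n$ converges almost everywhere to a map $\varphi\co\Omega\to\Chat$.
On each component, either $\varphi\equiv\infty$ or
\begin{equation}\label{Formula}
 d\varphi=d(\chi/z)+\alpha .
\end{equation}
By Weyl's lemma $\varphi$ is holomorphic, and it has a simple pole at $p$.
If $f$ is the limit of the $f_n$ on the component of $p$, we replace $f_n$ by $f_n+\chi(f-f_n)$, so that $\varphi_n=\varphi$ on $B$.

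Let $\psi$ be as in Part 2.
The functions $\psi\circ\varphi_n$ are uniformly bounded and have bounded energy $E$.
They agree with $\psi\circ f_n$ outside a compact set, and so they lie in $\Dir$.
They converge almost everywhere to $\psi\circ\varphi$, and so their differentials converge weakly to $d(\psi\circ\varphi)$.
Taking convex combinations proves Part 2.
In particular, $d(\psi\circ\varphi)$ lies in $L$.

Let $m(w)$ be the number of preimages of $w$ in $\Omega'$.
A small disk about $p$ is mapped injectively onto a neighborhood of $\infty$.
By \eqref{Formula}, the image of the rest of $\Omega'$ has finite Euclidean area, counted with multiplicity.
So $m-1$ is integrable on $\CC$.
By Theorem \ref{Lagrangian}, we have
\[
 \int_\CC m\,d\psi\wedge d\psi'=\int_\Omega d(\psi\circ\varphi)\wedge d(\psi'\circ\varphi)=0
\]
for all $\psi$ and $\psi'$ in $C^\infty_c(\CC)$.
Lemma \ref{Constancy} now gives $m=1$ almost everywhere.
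As $\varphi$ is open on $\Omega'$, it is injective there, and its image has full measure.
The functions $\psi$ are dense in $W^{1,2}(\Chat)$, and so $\varphi|_{\Omega'}$ is a chart.
\end{proof}

Let $\varphi\co\Omega'\to\Chat$ be a chart and let $L'=\varphi^*dW^{1,2}(\Chat)$.
The Hodge decomposition on the sphere says that the $L^2$ forms on $\Omega'$ are $L'\oplus*L'$.
Since $L'\subset L$ and $*L'\subset L^\perp$, we have
\begin{equation}\label{Split}
 \one_{\Omega'}L=L'\subset L .
\end{equation}

\begin{proposition}\label{Uniqueness}
If the domains of two charts meet, then they are equal, and the charts differ by a M\"obius transformation.
\end{proposition}

\begin{proof}
Let the charts be $\varphi_1$ and $\varphi_2$, with domains $\Omega'$ and $\Omega''$, and let $Y=\varphi_1(\Omega'\cap\Omega'')$.
By \eqref{Split}, the form $\one_Y\,d\psi$ is exact on $\Chat$ for every smooth $\psi$.
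So $Y$ has full measure, by Lemma \ref{Constancy}, and $\Omega'\subset\Omega''$.
By symmetry the domains agree.

M\"obius transformations carry charts to charts.
Suppose that $\varphi_1$ and $\varphi_2$ have a pole at the same point, with the same principal part, and let $\chi$ be a cutoff function at that point.
Each term on the right of
\[
 \varphi_1-\varphi_2=(1-\chi)\varphi_1-(1-\chi)\varphi_2+\chi(\varphi_1-\varphi_2)
\]
is the pullback of a smooth function on $\Chat$ by one of the charts.
So $d(\varphi_1-\varphi_2)$ lies in $L$.
Being holomorphic, it also lies in $*L$, and so it vanishes.

We may therefore normalize so that the charts agree on a component $U$ containing their pole, and then $\varphi_2=\varphi_1+c$ with $c$ locally constant.
Pick a finite $a$ in $\varphi_1(U)$, and apply the last paragraph to the charts $1/(\varphi_1-a)$ and $1/(\varphi_1+c-a)$.
Their difference is locally constant, and this forces $c=0$.
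\end{proof}

So the domains of charts form a $G$--invariant partition
\[
 \Omega=\bigsqcup_{i\in I}\Omega_i .
\]
We regard $\Omega_i$ as an open set of full measure in a Riemann sphere $\Sph_i$, on which we choose a round metric.
Each $g$ in $G$ extends to a M\"obius map $\Sph_i\to\Sph_{gi}$.
Functions and forms on $\Sph_i$ are regarded as living on $\Omega$ and vanishing off $\Omega_i$.

The next lemma says that $\Dir$ holds each sphere together, while different spheres are independent in the limit.

\begin{lemma}\label{Decouple}
\begin{enumerate}
\item If $f$ lies in $\Dir$, then $f|_{\Omega_i}$ lies in $W^{1,2}(\Sph_i)$.
\item Let $J\subset I$ be finite, and let $u_j$ be in $W^{1,2}(\Sph_j)$ for $j$ in $J$.
There are $f_n$ in $\Dir$ with $df_n\to\sum_J du_j$ in $L^2(\Omega)$ and $f_n\to u_j$ in $L^2_{\mathrm{loc}}(\Omega_j)$ for each $j$ in $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
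Identify $\Sph_i$ with $\Chat$ using a map $\varphi$ from Proposition \ref{Existence}.
Let $\psi$ and $\psi'$ be in $C_c^\infty(\CC)$, and let $g_n$ approximate $\psi\circ\varphi$ as in that proposition.

Suppose first that $f$ is bounded.
By \eqref{Split}, we have $df=du$ on $\Omega_i$ for some $u$ in $W^{1,2}(\Sph_i)$.
The products $fg_n$ lie in $\Dir$, and so $\int d(fg_n)\wedge d\psi'=0$.
In the limit,
\[
 \int_{\Sph_i}(f\,d\psi+\psi\,du)\wedge d\psi'=0 .
\]
The same holds with $u$ in place of $f$, by Stokes' theorem.
So $f-u$ is constant, by Lemma \ref{Constancy}.
A general $f$ is the limit in $L^2_{\mathrm{loc}}$ of its truncations, whose energies are bounded, and Part 1 follows from the Poincar\'e inequality on $\Sph_i$.

If $j\neq i$, then the $g_n$ restrict to elements of $W^{1,2}(\Sph_j)$ whose energies tend to zero.
So $\psi\circ\varphi$ is constant on $\Omega_j$ for every $\psi$, and $\varphi$ takes a single value $w_j$ there.
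In Part 2 we may assume that only $u_i$ is nonzero.
Approximate it in $W^{1,2}(\Sph_i)$ by functions $\psi$ that vanish at the $w_j$ with $j$ in $J-\{i\}$, and take a diagonal sequence of the corresponding $g_n$.
\end{proof}

\section{How the spheres are attached}\label{Measures.section}

If $M$ is made from hyperbolic pieces by gluing along tori, then the spheres are arranged in a tree and attached at parabolic points.
Each point of $\Omega$ has a projection to each sphere, and three points have distinct projections to at most one sphere.
We prove that this is always true on average.

\begin{theorem}[Attaching measures]\label{Measures}
There are Borel probability measures $\nu^i_x$ on $\Sph_i$, for $x$ in $\Omega$ and $i$ in $I$, that satisfy the following.
\begin{enumerate}
\item For $g$ in $G$, we have $g_*\nu^i_x=\nu^{gi}_{gx}$.
\item If $x$ lies in $\Omega_i$, then $\nu^i_x=\delta_x$. If $x$ and $y$ lie in $\Omega_j$ with $j\neq i$, then $\nu^i_x=\nu^i_y$.
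\item Let $k\geq2$, and let $\beta_i$ be alternating Borel functions on $(\Sph_i)^{k+1}$ with $|\beta_i|\leq1$. For all $x_0,\dots,x_k$ in $\Omega$, we have
\begin{equation}\label{Tripod}
 \sum_{i\in I}\ \Big|\int\beta_i\ d\nu^i_{x_0}\cdots d\nu^i_{x_k}\Big|\leq1 .
\end{equation}
\end{enumerate}
\end{theorem}

We couple the spheres weakly using the forms $E_n=E+D/n$, and take limits of harmonic measures.
Fix a nonprincipal ultrafilter $\omega$ on the natural numbers.

\subsection{Constructing the measures}

For $u$ in $W^{1,2}(\Sph_i)$, let $P_nu$ be the element of $\Dir$, unique up to a constant, such that
\begin{equation}\label{Pn}
 E_n(P_nu,g)=\int_{\Omega_i}\langle du,dg\rangle\qquad\text{for all $g$ in }\Dir .
\end{equation}
It minimizes $\|df-du\|^2+D(f)/n$ over $f$ in $\Dir$, the norm being taken over all of $\Omega$.
We fix the constant by asking that $P_nu-u$ have mean zero on $\Sph_i$.

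\begin{lemma}\label{Potentials}
Suppose that $u_n\to u$ in $W^{2,2}(\Sph_i)$, and that the $u_n$ are harmonic outside a fixed nonempty compact set $K\subset\Omega_i$.
Then $f_n=P_nu_n$ is continuous on $\Omega$, and
\begin{equation}\label{Max}
 \min_Kf_n\leq f_n\leq\max_Kf_n .
\end{equation}
Moreover, $f_n\to u$ locally uniformly on $\Omega_i$, and for $j\neq i$ the oscillation of $f_n$ on any compact subset of $\Omega_j$ tends to zero.
\end{lemma}

\begin{proof}
Let $v_n=f_n-u_n$.
For any $g$ in $\Dir$, minimality gives
\[
 \limsup\big(\|dv_n\|^2+D(f_n)/n\big)\leq\|dg-du\|^2 .
\]
As $du$ lies in $L$, the left side is zero.
If $g$ is smooth and compactly supported, then \eqref{Pn} gives
\[
 \Big|\int\langle dv_n,dg\rangle\Big|=\frac{|D(f_n,g)|}{n}\leq C\,\frac{\sqrt{D(f_n)}}{n}\,\|g\|_{L^2},
\]
and so $\Delta v_n\to0$ in $L^2(\Omega)$.
By Lemma \ref{Decouple} and the Poincar\'e inequality, the function $v_n$ minus its mean over $\Sph_j$ tends to zero in $W^{1,2}(\Sph_j)$, for every $j$.
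By the interior elliptic estimate, it tends to zero in $W^{2,2}_{\mathrm{loc}}(\Omega_j)$.
This proves everything but \eqref{Max}.

Let $g=(f_n-\max_Kf_n)_+$.
It restricts to an element of $W^{1,2}(\Sph_i)$ that vanishes on $K$, and so
\[
 E_n(g)\leq E_n(f_n,g)=-\int_{\Sph_i}g\,\Delta u_n=0 .
\]
So $g$ is constant, and hence zero.
The lower bound is the same.
\end{proof}

Let $\mathcal H_i$ be the space of functions in $W^{2,2}(\Sph_i)$ that are harmonic outside some compact subset of $\Omega_i$.
Since $\Omega_i$ has full measure, their Laplacians are dense among the $L^2$ functions of mean zero.
So $\mathcal H_i$ is dense in $W^{2,2}(\Sph_i)$, and hence in $C(\Sph_i)$.
For $u$ in $\mathcal H_i$, let
\[
 \nu^i_x(u)=\lim_\omega\,(P_nu)(x).
\]
This is linear in $u$ and lies between $\min u$ and $\max u$, by Lemma \ref{Potentials}.
It therefore defines a probability measure.
The same lemma gives Part 2 of the theorem.
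It also shows that the limit is unchanged if we normalize $P_nu$ to agree with $u$ at any one point of $\Omega_i$.
Since $E_n$ is $G$--invariant, Part 1 follows.

Applying the lemma to $u_n-u$ shows that, under its hypotheses, we have
\begin{equation}\label{Varying}
 \lim_\omega\,(P_nu_n)(x)=\nu^i_x(u),
\end{equation}
locally uniformly in $x$.

\subsection{Reducing to a finite network}

Let $J\subset I$ be a finite set that includes the spheres containing $x_0,\dots,x_k$, and let $\lambda>0$.
For each $j$ in $J$, choose a nonempty finite family $\{C_a\}_{a\in A_j}$ of disjoint Borel sets of positive area with compact closure in $\Omega_j$.
Let $A=\bigsqcup A_j$.
For $t$ in $\RR^A$, let
\begin{align*}
 Q_n(t)&=\min_{f\in\Dir}\Big(E_n(f)+\lambda\sum_{a\in A}\int_{C_a}(f-t_a)^2\Big),\\
 Q^j(t)&=\min_{u\in W^{1,2}(\Sph_j)}\Big(\int_{\Sph_j}|du|^2+\lambda\sum_{a\in A_j}\int_{C_a}(u-t_a)^2\Big),
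\end{align*}
where areas are taken in the round metrics.
The minima are attained uniquely, by \eqref{Poincare} and the Poincar\'e inequality on $\Sph_j$.

The quadratic form $Q_n$ vanishes exactly on the constants, and $Q_n(|t|)\leq Q_n(t)$.
Taking $t=\one_{\{a\}}-\one_{\{a'\}}$ shows that its off--diagonal entries are nonpositive.
So it is the energy of a connected network on $A$.
Likewise $Q^j$ is the energy of a connected network on $A_j$.
The two parts of Lemma \ref{Decouple} give $Q_n\geq\sum Q^j$ and $\limsup Q_n\leq\sum Q^j$.
So these networks satisfy the hypotheses of Lemma \ref{Cluster}.

For $b$ in $A_i$, let $\kappa_b$ be the minimizer for $Q^i(\one_{\{b\}})$.
It lies in $\mathcal H_i$, since
\begin{equation}\label{Kappa}
 -\Delta\kappa_b+\lambda\one_C\,\kappa_b=\lambda\one_{C_b},\qquad\text{where } C=\bigcup_{a\in A_i}C_a .
\end{equation}
The $\kappa_b$ are nonnegative and sum to one.

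\begin{claim}
If $j\neq i$, $a$ is in $A_j$, and $x$ is in $\Omega_j$, then $\lim_\omega h^i_n(a,b)=\nu^i_x(\kappa_b)$.
\end{claim}

\begin{proof}
Let $t_n=h^i_n(\,\cdot\,,b)$, and let $f_n$ be the minimizer for $Q_n(t_n)$.
We have
\[
 Q_n(t_n)\leq Q_n(\one_{\{b\}})\longrightarrow Q^i(\one_{\{b\}}).
\]
The terms of $Q_n(t_n)$ belonging to $\Sph_i$ already contribute at least $Q^i(\one_{\{b\}})$.
So $f_n\to\kappa_b$ in $W^{1,2}(\Sph_i)$, and
\begin{equation}\label{Ports}
 \int_{C_a}(f_n-t_{n,a})^2\longrightarrow0\qquad\text{for all $a$ outside }A_i .
\end{equation}

For $l$ in $J$, let $\mu_{n,l}=\lambda\sum_{a\in A_l}(t_{n,a}-f_n)\one_{C_a}$.
Then $E_n(f_n,g)=\sum_l\int g\,\mu_{n,l}$ for all $g$ in $\Dir$.
Each $\mu_{n,l}$ has integral zero.
For $l\neq i$ this is because $t_n$ minimizes $Q_n$ in the variables outside $A_i$, and for $l=i$ it then follows by taking $g=1$.
So we may solve $-\Delta u_{n,l}=\mu_{n,l}$ on $\Sph_l$.
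By \eqref{Kappa} and \eqref{Ports}, we may choose the constants so that $u_{n,i}\to\kappa_b$, and $u_{n,l}\to0$ for $l\neq i$, in $W^{2,2}$.

By \eqref{Pn} and Lemma \ref{Decouple}, the function $f_n-\sum_lP_nu_{n,l}$ is constant.
Restricting to $\Omega_i$ and using Lemma \ref{Potentials} shows that this constant tends to zero.
So $\lim_\omega f_n=\nu^i_x(\kappa_b)$ uniformly on $C_a$, by \eqref{Varying}, and the claim follows from \eqref{Ports}.
\end{proof}

\subsection{Refining the network}

Pick a point $z_b$ in each $C_b$.
For $\psi$ in $C(\Sph_i)$, let $R\psi=\sum_{b\in A_i}\psi(z_b)\kappa_b$, so that $|R\psi|\leq\max|\psi|$.
By \eqref{Kappa} we have $(\lambda-\Delta)R\psi=\lambda\widetilde\psi$, where $\widetilde\psi$ equals $\psi(z_b)$ on $C_b$ and equals $R\psi$ off $C$.

Fix $\lambda$, and let the diameters of the $C_b$ and the area of $\Sph_i-C$ tend to zero.
Then $\widetilde\psi\to\psi$ in $L^2$, and so $R\psi\to\lambda(\lambda-\Delta)^{-1}\psi$ uniformly.
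This in turn tends uniformly to $\psi$ as $\lambda\to\infty$.
As $C(\Sph_i)$ is separable, there is a sequence of choices along which the $z_b$ become dense and $R\psi\to\psi$ uniformly, for every $\psi$ and every $i$ in $J$.
Along this sequence, we have
\[
 \sum_{b\in A_i}\nu^i_x(\kappa_b)\,\delta_{z_b}\longrightarrow\nu^i_x\qquad\text{weakly.}
\]

Suppose that the $\beta_i$ are continuous.
Choose $a_l$ in the cluster of the sphere containing $x_l$, in such a way that $z_{a_l}\to x_l$.
Apply Lemma \ref{Cluster} to the functions $\beta_i(z_{b_0},\dots,z_{b_k})$, take the limit along $\omega$, and then refine.
The measure $\sum_bh^i_n(a_l,b)\delta_{z_b}$ tends to $\nu^i_{x_l}$.
This follows from the Claim if $x_l$ is outside $\Omega_i$, and otherwise the measure is $\delta_{z_{a_l}}$.
We obtain \eqref{Tripod} with the sum taken over $J$.

A Borel $\beta_i$ is a limit, in $L^1$ of the symmetrized product measure, of continuous functions bounded by one, and we may antisymmetrize these.
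As $J$ was arbitrary, Theorem \ref{Measures} is proved. \qed

\section{Proofs of the theorems}\label{Proof.section}

\begin{proof}[Proof of Theorem \ref{General}]
Choose $i$ so that $\Omega_i$ contains a lift of $S_0$, and let $\Gamma$ be its stabilizer in $G$.
This group acts on $\Sph_i$ by M\"obius transformations, and acts freely and properly on the open set $\Omega_i$.
So it is a torsion--free Kleinian group.
The translates of $\Omega_i$ are equal or disjoint, and so $S'=\Omega_i/\Gamma$ is a union of components of $S$.
It is compact and dense in $\Omega_\Gamma/\Gamma$, and so $\Omega_i=\Omega_\Gamma$.
Write $\overline N=\overline N_\Gamma$ and $N=\HH^3/\Gamma$.
Since $\widetilde M$ is contractible, the inclusion of $\Omega_i$ extends equivariantly over $\HH^3\cup\Omega_i$.
This gives the map $\overline N\to M$.

It remains to describe the ends of $\overline N$.

Replace each triangle of $\Omega_i$ by the ideal triangle in $\HH^3$ with the same vertices.
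This gives a piecewise smooth map $s\co S'\to\overline N$ whose image meets the boundary only at the vertices.

\begin{claim}
There is a constant $C$ such that every smooth compactly supported $2$--form $\eta$ on $N$ satisfies
\[
 \Big|\int_{S'}s^*\eta\,\Big|\leq C\,\|d\eta\|_\infty .
\]
\end{claim}

\noindent\textit{Proof of claim.}
For $x$, $y$, $z$ in $\Sph_i$, let $\beta_i(x,y,z)$ be the integral of the lift of $\eta$ over the oriented ideal triangle that they span, or zero if two of them agree.
This function is Borel, alternating, $\Gamma$--invariant, and bounded by $\pi\|\eta\|_\infty$.
By Stokes' theorem, its coboundary is the integral of $d\eta$ over an ideal tetrahedron.
So $|\delta\beta_i|\leq v_3\|d\eta\|_\infty$, where $v_3$ is the largest volume of such a tetrahedron.

Use $G$ to carry $\beta_i$ to a function $\beta_j$ for each $j$ in the orbit of $i$, and let
\[
 \beta(x,y,z)=\sum_{j\in Gi}\int\beta_j\ d\nu^j_x\,d\nu^j_y\,d\nu^j_z\qquad\text{for $x$, $y$, $z$ in }\Omega .
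\]
By Theorem \ref{Measures}, the sum converges absolutely and $\beta$ is $G$--invariant.
The $\nu^j_x$ are probability measures, and so $\delta\beta$ is the corresponding sum for the $\delta\beta_j$.
Using \eqref{Tripod} with $k=3$, we have
\[
 |\delta\beta|\leq v_3\|d\eta\|_\infty .
\]

The complex of ordered tuples of points of $\Omega$ is a free resolution of $\ZZ$ over $\ZZ G$.
Order the vertices of $S$, and record the vertices of a lift of each triangle, with the sign given by the orientation.
This gives a cycle $\zeta$ in the coinvariants that represents the image of $[S]$ in $H_2(G)=H_2(M)$.
That image is zero, and so $\zeta=\partial\xi$ for a finite chain $\xi$, which does not depend on $\eta$.

The vertices of a triangle lie in a single sphere.
By Part 2 of Theorem \ref{Measures} and alternation, all other spheres contribute zero to $\beta$ on this triple.
So
\[
 \int_{S'}s^*\eta=\beta(\zeta)=\delta\beta(\xi),
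\]
and the claim holds with $C=v_3\|\xi\|_1$.

\medskip

Since $\HH^3\cup\Omega_i$ is contractible, there is a piecewise smooth homotopy $H$ in $\overline N$ from the inclusion of $S'$ to $s$.
Let $K$ be a compact neighborhood of its image.
Let $O$ be a half ball about a point of $S'$, small enough to miss $s(S')$.
The local degree of $H$ is $\pm1$ on $O\cap N$, and is zero outside $K$.
Note that $O\cap N$ has infinite volume.

Suppose that $N-K$ also has infinite volume.
For any $\epsilon>0$, there are then smooth $3$--forms $\rho_0$ and $\rho_1$, compactly supported in $O\cap N$ and $N-K$ respectively, each with integral one and with norm less than $\epsilon$ everywhere.
As $N$ is connected and oriented, we have $\rho_0-\rho_1=d\eta$ with $\eta$ compactly supported.
Stokes' theorem and the Claim give
\[
 1=\Big|\int H^*d\eta\,\Big|=\Big|\int_{S'}s^*\eta\,\Big|\leq2C\epsilon,
\]
which is absurd for small $\epsilon$.
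So $N-K$ has finite volume.

The injectivity radius of $N$ tends to infinity at $S'$, and so is bounded below on $K\cap N$.
Choose a Margulis constant so small that the thin part misses $K$.
Bounded neighborhoods of $K\cap N$ have compact closure in $\overline N$, and $N-K$ holds only finitely many disjoint embedded balls of a given radius.
So the union of $S'$ and the thick part is compact, and the thin part has finitely many components.
Each of these has finite volume, and is therefore a solid torus or a rank two cusp.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Extend the prescribed conformal structure arbitrarily over the tori, and apply Theorem \ref{General} to a component $S_0$ of genus at least two.
Then $\Gamma$ is nonelementary, and so $S'$ contains no tori.
Let $N_0$ be the compact manifold obtained from $\overline N_\Gamma$ by removing the cusps, oriented compatibly with $S'$.

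As the pair is atoroidal and $M$ is aspherical, we may homotope the map to $M$ so that it carries the cusp tori into tori of $S$.
We obtain a $\pi_1$--injective map
\[
 \iota\co(N_0,\partial N_0)\longrightarrow(M,S).
\]
The class $\iota_*[N_0]$ is a multiple of $[M]$, and $[S_0]$ has coefficient one in its boundary.
So $\iota_*[N_0]=[M]$.

The map $\iota$ lifts to the cover of $(M,S)$ corresponding to $\Gamma$.
By duality, the third relative homology of this cover is $H^0(G;\ZZ[G/\Gamma])$.
This group is zero if the index of $\Gamma$ is infinite, and is otherwise generated by the transfer of $[M]$, which projects to $[G:\Gamma]\,[M]$.
So $\Gamma=G$, and $\iota\co N_0\to M$ is a homotopy equivalence.

Naturality of the cap product now shows that $\iota$ is an isomorphism on relative homology.
By the five lemma, it is an isomorphism on the homology of the boundaries.
So it is a bijection on their components, and has degree one on each.
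In particular, $S'$ is the union of all the components of $S$ that are not tori.
A degree one map of tori is homotopic to a homeomorphism, and the theorem follows.\footnote{If $S$ has no tori, then $S'=S$ and $\Gamma=G$, so that $\Omega_i=\Omega$. Equation \eqref{Formula} is then the formula for the developing map stated at the outset.}
\end{proof}

The corollaries use Thurston's theorem for closed Haken manifolds, but only after a manifold has been found.

\begin{proof}[Proof of Corollary \ref{Carpet}]
Kapovich and Kleiner \cite{KK} show that the peripheral circles of the carpet fall into finitely many orbits, that their stabilizers are closed hyperbolic surface groups, and that the group $G$ forms a $\mathrm{PD}_3$--pair with these subgroups.
The orientation preserving subgroup $G^+$ has index at most two and contains no $\ZZ^2$.
So Theorem \ref{Main} realizes it, with its peripheral structure, by a compact hyperbolizable manifold $N_0$ with incompressible boundary.

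Distinct peripheral circles are disjoint, and so their stabilizers intersect trivially.
So $N_0$ is acylindrical, and it has a hyperbolic metric with totally geodesic boundary, by Thurston's theorem applied to the double \cite{Kapovich}.
Conjugation by an element of $G$ preserves the peripheral structure of $G^+$.
By Waldhausen's theorem and Mostow rigidity for the double, it is induced by a unique isometry of the universal cover of $N_0$.
The resulting action of $G$ is proper, as $G^+$ has finite index, and is free, as $G$ is torsion--free.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Closed}]
When an orientable $\mathrm{PD}_3$--group splits nontrivially over an orientable $\mathrm{PD}_2$--group, each vertex group forms an orientable $\mathrm{PD}_3$--pair with its incident edge groups \cite[Section 8]{BE}.
Theorem \ref{Main} realizes these pairs by compact irreducible manifolds with incompressible boundary.
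The identification of the edge groups is induced by a homeomorphism of surfaces.
Gluing by this homeomorphism gives a closed atoroidal Haken manifold with the given fundamental group, and it is hyperbolic by Thurston's theorem.
\end{proof}

\end{document}
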